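# Marginal triviality of the 4D Ising and $\phi^4_4$ models from a second moment estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Aizenman and Duminil-Copin that the scaling limits of the four-dimensional nearest-neighbor Ising and $\phi^4$ models, at or near the critical point, are Gaussian. Two random current clusters that meet have a rightmost intersection point. When the bubble diagram is large, one weighted second moment estimate shows that a given intersection point is unlikely to be the rightmost one. When the bubble is not large, the tree diagram is already small. No mixing theorem, regular scales or backbone estimates are needed. A short additional recursion recovers the logarithmic rate and the improved tree diagram bound.

## 1 Introduction

### 1.1 The continuum limit in four dimensions

Constructive field theory asks whether lattice $\phi^4$ measures can be tuned so as to have an interacting continuum limit. Statistical mechanics asks for the law of the large-scale fluctuations of a critical ferromagnet. In dimensions $d>4$, Aizenman [A82] and Fröhlich [F82] showed that in both settings only Gaussian fields arise. For $d=4$ the weakly coupled case was treated by renormalization group methods [GK85, HT87, BBS14].

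The general four-dimensional result is due to Aizenman and Duminil-Copin [AD21]. It is surveyed in [A21] and was extended to long-range interactions by Panis [P23]. These proofs select scales on which the two-point function is regular, control the backbones of random currents across annuli, and establish a mixing theorem for currents with sources. Our purpose is to prove the theorem without these three steps.

### 1.2 Statement of the main result

Write $|\cdot|$ for the sup norm and $\Lambda_R=\{x\in\mathbb Z^4:|x|\le R\}$. Let $\rho(d\phi)$ be either $e^{-\lambda\phi^4+b\phi^2}d\phi$, with $\lambda>0$ and $b\in\mathbb R$, or the Ising measure $\delta_1+\delta_{-1}$. For $J\ge0$, let $\langle\cdot\rangle$ be the limit as $R\to\infty$ of the probability measures proportional to
$$\exp\Big(J\sum_{\{x,y\}\subset\Lambda_R,\ x\sim y}\phi_x\phi_y\Big)\prod_{x\in\Lambda_R}\rho(d\phi_x).$$
Let $J_c(\rho)$ be the supremum of the $J$ for which $\sum_x\langle\phi_0\phi_x\rangle<\infty$. By [ABF87] this is also the threshold for long-range order. As in [AD21], the requirement that the limiting two-point function vanish at infinity is imposed by taking $J\le J_c(\rho)$. The ordered phase is not treated there or here.

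For a continuous, compactly supported $f:\mathbb R^4\to\mathbb R$, put
$$T_{f,L}=\Sigma_L^{-1/2}\sum_xf(x/L)\phi_x,\qquad \Sigma_L=\Big\langle\Big(\sum_{x\in\Lambda_L}\phi_x\Big)^2\Big\rangle .$$

**Theorem 1.1 (Gaussianity; [AD21, Theorem 1.2]).** *Let $L\to\infty$, with $\rho$ and $J\le J_c(\rho)$ depending on $L$ in an arbitrary way. Every limit in distribution of the family $(T_{f,L})_f$ is a centered Gaussian process.*

### 1.3 The tree diagram and its improvement

Rescaling the field does not change $T_{f,L}$, so from now on we normalize it by $\langle\phi_0^2\rangle=1$. Define
$$G(x)=\langle\phi_0\phi_x\rangle,\qquad \bar G(x)=G(x)+J\sum_{y\sim x}G(y),\qquad B_r=\sum_{x\in\Lambda_r}G(x)^2 .$$
Let $U_4(x,y,z,t)$ be the joint fourth cumulant of $\phi_x,\phi_y,\phi_z,\phi_t$. Constants $c,C>0$ may change from line to line and never depend on $\rho$, $J$ or $L$.

The method also yields two quantitative statements.

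**Theorem 1.2 (Improved tree diagram bound).** *For $J\le J_c(\rho)$, $|x-y|\ge L$ and $|z-t|\ge L$,*
$$|U_4(x,y,z,t)|\le \frac{C}{B_L^{\,c}}\sum_{u}\bar G(u-x)\bar G(u-y)\bar G(u-z)\bar G(u-t).$$

**Proposition 1.3.** *For every $f$ there is $C_f$ such that, for $J\le J_c(\rho)$, $L\ge16$ and $z\in\mathbb C$, we have $\langle T_{|f|,L}^2\rangle\le C_f$ and*
$$\Big|\langle e^{zT_{f,L}}\rangle-e^{z^2\langle T_{f,L}^2\rangle/2}\Big|\le C_f\,|z|^4\,e^{|z|^2\langle T_{|f|,L}^2\rangle/2}\,\varepsilon_L,\qquad \varepsilon_L=(\log L)^{-c}. \tag{1.1}$$

For the Ising model, Griffiths' inequality gives $G(x)\ge \tanh (J)\,G(y)$ when $y\sim x$, so $\bar G\le CG$. Theorem 1.2 is then [AD21, Theorem 1.3]. Proposition 1.3 gives the rate of [AD21, Propositions 1.4 and 7.2] for the Ising and $\phi^4$ models, in the form used in [P23]. We do not assume that $L$ is below the correlation length. The other single-site measures of the Griffiths–Simon class, which [AD21, Section 7] also discusses, are not considered.

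**Organization of the proof.** By [A82], $|U_4|$ is bounded by the weight of the event that two independent clusters meet. Summing over all intersection points gives the tree diagram. We sum only over the rightmost ones. The gain is the probability that two clusters issued from $u$ do not meet to the right of $u$.

To bound this probability, we count intersections at $u+v$ with weight $1/B_{|v|}$. The mean of the count diverges with the bubble, and its second moment is asymptotic to its squared mean. This works because the two-point connectivity bound for the clusters holds with constant exactly one. If the bubble is much smaller than $\log L$, Sobolev's inequality shows that the tree diagram needs no improvement.

Several ingredients come from earlier work.

- The guiding idea, that clusters which meet once meet again, is that of [AD21]. So are the two-point connectivity bound, the switching at the boundary of a block, the diagonal monotonicity of $\widehat G$, the slow growth of the bubble, and the use of a random variable concentrated near $1$ to move a source. We prove the versions we need, and no result of [AD21] is assumed.
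- That the tree diagram suffices when the infrared bound is not saturated goes back to [A82, F82].
- Extremal-point decompositions and Green-function-weighted sums are classical for random walks [L91].

What is new is the rightmost-point reduction for currents, and the observation that a second moment then replaces the multi-scale analysis.

**Organization of the article.** Section 2 concerns the two-point function and Section 3 the clusters. Section 4 proves Theorem 1.1. Section 5, which is not needed for that theorem, proves Theorem 1.2 and Proposition 1.3. The appendix contains the random current computations and one consequence of reflection positivity.

## 2 The two-point function

Before normalization, Griffiths' inequalities show that the correlations at $J_c$ are the increasing limits of those at $J<J_c$. Our bounds are uniform and pass to this limit. We therefore assume $J<J_c$, so that $G$ is summable. Let $\widehat G(p)=\sum_xG(x)e^{ip\cdot x}$ for $p\in[-\pi,\pi]^4$. We use two classical facts.

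*Infrared bound.* With our normalization,
$$J\le C,\qquad 0\le\widehat G(p)\le C|p|^{-2},\qquad 0\le G(x)\le C(1+|x|)^{-2}. \tag{2.1}$$
Indeed, $\widehat G(p)\le C/(J|p|^2)$ by [FSS76], and $G(x)\le C/(J(1+|x|)^2)$ by [So82]. Since $G(0)=1$, this gives $J\le C$, and it gives (2.1) when $J\ge1/16$. When $J<1/16$, we use Simon's inequality $G(x)\le J\sum_{y\sim x}G(y)$ for $x\neq0$ [S80, BFS82], which yields $G(x)\le2^{-|x|}$.

*Messager–Miracle-Solé monotonicity* [MM77, Sc77, H77]. The function $G$ is invariant under the lattice symmetries, and
$$G(x+e_1)\le G(x)\ \text{ if }x_1\ge0,\qquad G(x+e_1-e_2)\le G(x)\ \text{ if }x_1\ge x_2. \tag{2.2}$$
In particular $G(y)\le G(x)$ whenever $|y|\ge4|x|$.

By (2.1), we have $1\le B_r\le C\log(2+r)$ and $B_{3r}\le B_r+C\le CB_r$. These bounds will be used without comment.

**Lemma 2.1 (Averaged gradient bound).** *For $v\neq0$ and $R\ge2|v|$,*
$$\sum_{|w|>R}|w|^{-2}\,|G(w-v)-G(w)|\le C|v|/R .$$

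*Proof.* Let $s\ge R$. The region $\{s/2\le|w|\le3s\}$ meets $O(s^3)$ lines parallel to a given axis, each in at most two segments. On each segment $G$ is unimodal by (2.2) and is $O(s^{-2})$. Hence the absolute increments of $G$ along the edges of the region sum to $O(s)$. Telescoping along a shortest path from $0$ to $-v$ gives
$$\sum_{s<|w|\le2s}|G(w-v)-G(w)|\le C|v|s.$$
Divide by $s^2$ and sum over $s=2^kR$, $k\ge0$. ∎

The quantity
$$Z_r=\sup_{|p|\le1/r}|p|^2\widehat G(p)$$
measures how nearly the infrared bound is saturated beyond distance $r$. Saturation at one scale forces it at all shorter scales:
$$|p|^2\widehat G(p)\le C|p'|^2\big(\widehat G(p')+1\big)\qquad\text{whenever }|p|\le|p'|. \tag{2.3}$$
This inequality is proved in Appendix A.2.

**Lemma 2.2 (Growth of the bubble).** *For integers $r\ge2$, we have $Z_r^2\log r\le CB_r$ and $B_{r^2}\le CB_r$.*

*Proof.* Put $\widehat B_r=\int_{|p|>1/r}\widehat G(p)^2dp$. For $|p|>1/r$, the average of $|1-e^{ip\cdot v}|^2$ over $v\in\Lambda_r$ is at least $c$. Parseval's identity and Lemma 2.1, with $R=2r$, give
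$$\widehat B_r\le C\max_{v\in\Lambda_r}\sum_w\big(G(w-v)-G(w)\big)^2\le C(B_{3r}+1)\le CB_r .$$
By (2.3), $Z_r|p|^{-2}\le C(\widehat G(p)+1)$ for $|p|>1/r$. Squaring and integrating proves the first claim.

The modes $|p|\le r^{-2}$ contribute $O(r^{-4})$ to each value of $G$, hence $O(1)$ to its norm in $\ell^2(\Lambda_{r^2})$. Therefore
$$B_{r^2}\le C(1+\widehat B_{r^2})\le C(1+\widehat B_r+Z_r^2\log r)\le CB_r. \qquad ∎$$

## 3 Random current intersection probabilities

### 3.1 Clusters and their local times

Consider pairs $(\mathcal C,\ell)$, where $\mathcal C\subset\mathbb Z^4$ and $\ell:\mathbb Z^4\to[0,\infty)$ vanishes outside $\mathcal C$. For the Ising model, $\mathcal C$ will be the cluster of the sources in a double random current and $\ell$ its indicator function. The next proposition, proved in Appendix A.1, contains everything we use about currents. It lets us treat the Ising and $\phi^4$ models together.

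Let ${\rm Av}_S$ be the event $\{\mathcal C\cap S=\emptyset\}$. Under a product measure, primes refer to the second copy and $\mathcal T=\mathcal C\cap\mathcal C'$.

**Proposition 3.1.** *There are measures $M_{xy}=M_{yx}$ on pairs $(\mathcal C,\ell)$, of total mass $G(x-y)$, with the following properties. For every finite $S$, writing $m_S(x,y)=M_{xy}[{\rm Av}_S]$:*

(a) $\ 0\le m_S(x,v)\,G(v-y)-M_{xy}[\ell_v;{\rm Av}_S]\le G(x-v)\,M_{vy}[{\rm Av}_S^c]$;

(b) $\ M_{xy}[\ell_v\ell_w;{\rm Av}_S]\le G(v-w)\big(m_S(x,v)\,G(w-y)+m_S(x,w)\,G(v-y)\big)$;

(c) $\ M_{xy}[u\in\mathcal C;{\rm Av}_S]\le2\,m_S(x,u)\,\bar G(u-y)$;

(d) $\ |U_4(x,y,z,t)|\le2\,M_{xy}\otimes M_{zt}[\mathcal T\ne\emptyset]$.

For $S=\emptyset$, property (a) says that $M_{xy}[\ell_v]=G(x-v)G(v-y)$, and (b) bounds the second moment by the corresponding expression for a random walk. Theorem 1.1 uses (a) and (b) only in this case.

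### 3.2 The rightmost intersection

Let $\mathbb H_r=\{v\in\Lambda_r:v_1>0\}$.

**Lemma 3.2.** *For every $r$,*
$$|U_4(x,y,z,t)|\le8\sum_u\bar G(u-y)\,\bar G(u-t)\;M_{ux}\otimes M_{uz}\big[\mathcal T\cap(u+\mathbb H_r)=\emptyset\big].$$
*In each term separately, one may exchange $x$ with $y$, and $z$ with $t$.*

*Proof.* By (c) with $S=\emptyset$, the set $\mathcal T$ is finite almost everywhere. If it is not empty, it has a point $u$ with maximal first coordinate. So (d) gives
$$|U_4(x,y,z,t)|\le2\sum_uM_{xy}\otimes M_{zt}\big[u\in\mathcal T,\ \mathcal T\cap(u+\mathbb H_r)=\emptyset\big].$$
Each term is symmetric in $x,y$ and in $z,t$. Apply (c) to the first cluster with $S=\mathcal C'\cap(u+\mathbb H_r)$, and then to the second with $S=\mathcal C\cap(u+\mathbb H_r)$. ∎

## 4 Proof of Gaussianity

### 4.1 A non-intersection bound and its consequence

Fix $L\ge16$ and set
$$r=\lfloor L^{1/4}\rfloor,\qquad F(x)=e^{-|x|/L},\qquad h=G*F .$$
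Whatever $G$ may be, $h$ inherits from $F$ the bounds
$$e^{-|v|/L}\le h(u+v)/h(u)\le e^{|v|/L}. \tag{4.1}$$
Define the probability measures $\mathbf P^u=h(u)^{-1}\sum_xF(x)M_{ux}$, and let
$$q_L=\sup_u\ \mathbf P^u\otimes\mathbf P^u\big[\mathcal T\cap(u+\mathbb H_r)=\emptyset\big].$$

**Proposition 4.1 (Non-intersection bound).** $\ q_L\le C(\log 2B_r)^{-1/2}$.

We first deduce the main theorem from this estimate.

*Proof of Theorem 1.1.* Put
$$\Sigma_F=\sum_{x,y}F(x)F(y)G(x-y),\qquad U_F=\sum_{x,y,z,t}F(x)F(y)F(z)F(t)\,|U_4(x,y,z,t)| .$$
By (4.1), $\bar G*F\le Ch$. Lemma 3.2 therefore gives $U_F\le Cq_L\|h\|_4^4$.

Sobolev's inequality on $\mathbb Z^4$ states that $\|h\|_4^2\le C\|\nabla h\|_2^2$. For $|p|\le1/r$ we have $|p|^2\widehat G^2\le Z_r\widehat G$, and for $|p|>1/r$ we have $|p|^2\widehat G^2\le Cr^4|p|^2$. Hence
$$\|h\|_4^2\le C\int|p|^2\widehat G^2|\widehat F|^2dp\le CZ_r\Sigma_F+Cr^4\|\nabla F\|_2^2\le C(Z_r+L^{-1})\,\Sigma_F .$$
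The last step uses $\|\nabla F\|_2^2\le CL^{-2}\|F\|_2^2\le CL^{-2}\Sigma_F$.

Next, tile $\mathbb Z^4$ by translates of $\Lambda_L$ and bound $F$ by its maximum on each tile. These maxima have a bounded sum, so the triangle inequality gives $\Sigma_F\le C\Sigma_L$. With Lemma 2.2 we obtain
$$\frac{U_F}{\Sigma_L^2}\le C\,q_L\,\frac{B_r}{\log L}. \tag{4.2}$$
The function $t/\sqrt{\log 2t}$ increases on $[1,\infty)$, and $B_r\le C\log L$. By Proposition 4.1, the right side of (4.2) is thus at most $C(\log\log L)^{-1/2}$.

It remains to pass from the fourth cumulant to the law. We use two theorems of Newman on zero-field ferromagnetic Ising models. First, each $2n$-point function is at most its Wick sum [N75b]. Second, a nonnegative linear combination $X$ of spins satisfies
$$\langle e^{tX}\rangle=e^{\gamma t^2}\prod_j(1+t^2/\alpha_j^2),$$
with $\gamma\ge0$ and real $\alpha_j$ [N75a]. Since $\log(1+s)\ge s-s^2/2$ for $s\ge0$, this gives, for real $t$,
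$$\log\langle e^{tX}\rangle\ge \tfrac12t^2\langle X^2\rangle-\tfrac1{24}t^4|u_4(X)|,$$
where $u_4$ is the fourth cumulant. Both inequalities pass to our models through the approximation in Appendix A.1.

Take $T=T_{f,L}$, $X=T_{|f|,L}$ and $t=|z|$. By the first theorem, each moment of $T$ differs from its Gaussian value by no more than the corresponding moment of $X$ does. Summing the exponential series,
$$\big|\langle e^{zT}\rangle-e^{z^2\langle T^2\rangle/2}\big|\le e^{t^2\langle X^2\rangle/2}-\langle e^{tX}\rangle\le\tfrac1{24}t^4\,|u_4(X)|\,e^{t^2\langle X^2\rangle/2}. \tag{4.3}$$
Since $|f(x/L)|\le C_fF(x)$, we have $\langle X^2\rangle\le C_f$ and $|u_4(X)|\le C_fU_F/\Sigma_L^2$. This proves (1.1) with $\varepsilon_L=(\log\log L)^{-1/2}$.

Taking $z$ imaginary shows that every limit of $T_{f,L}$ is a centered Gaussian variable. As $T_{f,L}$ is linear in $f$, the joint limits are Gaussian too. ∎

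### 4.2 Derivation of the non-intersection bound (Proposition 4.1)

The argument uses only (4.1) and Proposition 3.1, so we may place $u$ at the origin. For $v,w\in\Lambda_r$, properties (a) and (b) give
$$\mathbf E^0[\ell_v]\ge e^{-r/L}G(v),\qquad \mathbf E^0[\ell_v\ell_w]\le e^{r/L}G(v-w)\big(G(v)+G(w)\big). \tag{4.4}$$
Define
$$\omega(v)=\frac1{B_{|v|}},\qquad X=\sum_{v\in\mathbb H_r}\omega(v)\,\ell_v\ell'_v,\qquad K=\sum_{v\in\mathbb H_r}\omega(v)\,G(v)^2 .$$
If $X>0$, then $\mathcal T$ meets $\mathbb H_r$.

The sum of $G^2$ over the hyperplane $\{v_1=0\}$ is bounded, and so are the ratios $B_n/B_{n-1}$. Consequently
$$2K\ge\sum_{n=1}^r\frac{B_n-B_{n-1}}{B_n}-C\ge c\log B_r-C .$$
We may assume that $K\ge1$ and $K\ge c\log 2B_r$, since otherwise $B_r\le C$ and there is nothing to prove.

Write $\mathbf E=\mathbf E^0\otimes\mathbf E^0$. By (4.4), symmetry in $v,w$ and Minkowski's inequality,
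$$\mathbf E[X]\ge e^{-2r/L}K,\qquad \mathbf E[X^2]^{1/2}\le e^{r/L}\big(\sqrt{2I_1}+\sqrt{2I_2}\big).$$
Here, with sums over $v,w\in\mathbb H_r$ such that $|v|\le|w|$,
$$I_1=\sum\omega(v)\omega(w)\,G(v)^2G(w-v)^2,\qquad I_2=\sum\omega(v)\omega(w)\,G(w)^2G(w-v)^2 .$$

*Bound on $I_1$.* Fix $v$ and sum $\omega(w)G(w-v)^2$ over $w$. The sites with $|w|\le2|v|$ contribute at most $B_{3|v|}/B_{|v|}\le C$. For $|w|>2|v|$,
$$G(w-v)^2\le G(w)^2+C|w|^{-2}|G(w-v)-G(w)|,$$
and the last term has a bounded sum by Lemma 2.1. Therefore
$$I_1\le\sum_{v\in\mathbb H_r}\omega(v)G(v)^2\Big(C+\sum_{w\in\mathbb H_r,\ |w|>|v|}\omega(w)G(w)^2\Big)\le\tfrac12K^2+CK .$$

*Bound on $I_2$.* Fix $w$ and sum $\omega(v)G(w-v)^2$ over $v$. The sites with $|v|\le|w|/2$ contribute at most $C$, by (2.1). The others contribute at most $B_{2|w|}/B_{|w|/2}\le C$. Hence $I_2\le CK$.

Thus $\mathbf E[X^2]^{1/2}\le e^{r/L}(K+C\sqrt K)$. By Cauchy–Schwarz,
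$$\mathbf P^0\otimes\mathbf P^0[X=0]\le1-\frac{\mathbf E[X]^2}{\mathbf E[X^2]}\le\frac{6r}L+\frac C{\sqrt K}\le\frac{C}{\sqrt{\log2B_r}}. \qquad ∎$$

This completes the proof of Theorem 1.1.

## 5 The logarithmic correction

We keep the notation of Section 4. The quantitative results follow from a sharper form of Proposition 4.1.

**Proposition 5.1.** *We have $q_L\le CB_L^{-c}$. Moreover, if $|x-u|\ge L/2$ and $|z-u|\ge L/2$, then*
$$M_{ux}\otimes M_{uz}\big[\mathcal T\cap(u+\mathbb H_r)=\emptyset\big]\le CB_L^{-c}\,G(u-x)G(u-z).$$

*Proof of Proposition 1.3 and Theorem 1.2.* We may take $c\le1$. The right side of (4.2) is then at most $CB_L^{1-c}/\log L\le C(\log L)^{-c}$, and (4.3) gives Proposition 1.3.

For Theorem 1.2, every site $u$ is at distance at least $L/2$ from one of $x,y$ and from one of $z,t$. Insert Proposition 5.1 into Lemma 3.2, with these two points in the roles of $x$ and $z$. If $L<16$, then $B_L\le C$ and Lemma 3.2 alone suffices. ∎

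To prove Proposition 5.1 we again place $u$ at the origin. We may assume $J>0$, so that $G>0$.

### 5.1 Moving a source

A *source* is a summable function $g\ge0$, not identically zero. A site $x$ is identified with the source $\delta_x$. Set
$$h_g=G*g,\qquad \kappa_v=\frac{h_g(v)}{h_g(0)},\qquad \mathbf P_g=\frac1{h_g(0)}\sum_xg(x)M_{0x},\qquad\pi_g(S)=\mathbf P_g[{\rm Av}_S].$$
Property (a) gives $\mathbf E_g[\ell_v]=\kappa_vG(v)$ and
$$\pi_v(S)-\eta_v\le\frac{\mathbf E_g[\ell_v;{\rm Av}_S]}{\kappa_vG(v)}\le\pi_v(S),\qquad \eta_v=\frac1{h_g(v)}\sum_yg(y)M_{vy}[{\rm Av}_S^c]. \tag{5.1}$$

For $R\ge2$, call $g$ *$R$-flat* if $|\kappa_v-1|\le1/R$ on $\Lambda_R$. By (4.1), every translate of $F$ is $r$-flat. If $g$ is $R$-flat, $S\subset\Lambda_s$ with $s\ge2$, and $s^6<|v|\le R$, then (c) and a union bound over $S$ give
$$\eta_v\le Cs^4|v|^{-2}\le C/s. \tag{5.2}$$

**Lemma 5.2.** *Let $A$ be a nonempty finite set on which $\kappa_v\ge(1+\delta)^{-1}$, where $0\le\delta\le1$. Put*
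$$W=\sum_{v\in A}G(v)^2,\qquad \bar\pi_A(S)=\frac1W\sum_{v\in A}G(v)^2\pi_v(S).$$
*Then*
$$-\max_{v\in A}\eta_v-C\sqrt{\delta+1/W}\le\pi_g(S)-\bar\pi_A(S)\le C\sqrt{\delta+1/W}.$$

*Proof.* The variable $\mathbf N=W^{-1}\sum_{v\in A}G(v)\ell_v/\kappa_v$ has mean $1$. By (b),
$$\mathbf E_g[\mathbf N^2]\le\frac{2(1+\delta)}{W^2}\sum_{v\in A}G(v)^2\sum_{w\in A}G(w)G(w-v).$$
In the inner sum, the sites with $|w|\le2|v|$ contribute $O(1)$, by (2.1). For the others, Lemma 2.1 lets us replace $G(w-v)$ by $G(w)$ at a total cost of $O(1)$. The inner sum is thus at most $C+\sum_{w\in A,\,|w|>|v|}G(w)^2$, and so
$$\mathbf E_g[\mathbf N^2]\le(1+\delta)(1+C/W).$$
By Cauchy–Schwarz, $|\pi_g(S)-\mathbf E_g[\mathbf N;{\rm Av}_S]|\le C\sqrt{\delta+1/W}$. Now apply (5.1). ∎

### 5.2 The choice of scales

Most of the bubble is carried by flat sites. If $x$ is not $R$-flat, then $G(x)\le R\sum_{v\in\Lambda_R}|G(x-v)-G(x)|$. Lemma 2.1 therefore gives
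$$\sum_{|x|>R^6,\ x\text{ not }R\text{-flat}}G(x)^2\le C. \tag{5.3}$$

A fixed fraction of the bubble is carried by the cone
$$\Gamma=\{v:\ v_2,v_3,v_4\ge0,\ \ v_2+v_3+v_4\le v_1\}.$$
Indeed, for $s=1,2,4,\dots$ the shell $\{s\le|v|<2s\}$ contains at least $cs^4$ points of $\Gamma$. At each of them, $G$ is at least its maximum over $\{8s\le|y|<16s\}$. Summing over shells, and including the origin, we get
$$\sum_{v\in\Gamma\cap\Lambda_R}G(v)^2\ge cB_R. \tag{5.4}$$

Fix a large constant $D\ge2$. Let $r_0=2$, and let $r_{k+1}$ be the least integer $s$ with $B_s\ge DB_{r_k^6}$, or $\infty$ if there is none. Let $n$ be the last index with $r_n\le r$. For $k\le n$ we have $r_k\ge2^k$ and $B_{r_k}\ge2^k$. Lemma 2.2 gives $B_{r_{k+1}}\le CB_{r_k}$ for $k<n$, and $B_L\le CB_r\le CB_{r_n}$. Hence
$$B_L\le C^{n+1}. \tag{5.5}$$
In particular we may assume $n\ge2$.

For $k<n$, let $A_k$ be the set of $r_k$-flat sites $x$ with $r_k^6<|x|\le r_{k+1}$. If $D$ is large enough, (5.3) and (5.4) give
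$$\sum_{v\in A_k\cap\Gamma}G(v)^2\ge cB_{r_{k+1}}, \tag{5.6}$$
and the same holds for every image of $\Gamma$ under a lattice symmetry.

Write $\mathbf P$, $\mathbf E$ and $\pi$ for the objects attached to the translate of $F$ that defines $\mathbf P^u$. Put $\epsilon_k=2^{-k/2}$. Let $k\le n-2$ and $S\subset\Lambda_{r_k}$. By Lemma 5.2 and (5.2), every $r_{k+1}$-flat source $g$ satisfies $|\pi_g(S)-\bar\pi_{A_k}(S)|\le C\epsilon_k$. This applies to the translate of $F$ and to each site of $A_{k+1}$. Therefore
$$|\pi_v(S)-\pi(S)|\le C\epsilon_k\qquad\text{for }v\in A_{k+1},\ S\subset\Lambda_{r_k}. \tag{5.7}$$

### 5.3 Proof of Proposition 5.1

*The recursion.* Let $Y_k$ be the indicator of $\{\mathcal T\cap\mathbb H_{r_k}=\emptyset\}$, and let $p_k=\mathbf E\otimes\mathbf E[Y_k]$. Fix $k\le n-2$ and put
$$A=A_{k+1}\cap\Gamma,\qquad W=\sum_{v\in A}G(v)^2,\qquad X=\sum_{v\in A}\ell_v\ell'_v .$$
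For $v,w\in A$ and $S\subset\Lambda_{r_k}$, we obtain from (5.1), (5.2), (b) and (5.7) that
$$\mathbf E[\ell_v;{\rm Av}_S]\ge\big(\pi(S)-C\epsilon_k\big)\,\mathbf E[\ell_v],$$
$$\mathbf E[\ell_v\ell_w;{\rm Av}_S]\le C\big(\pi(S)+\epsilon_k\big)\,G(v-w)\big(G(v)+G(w)\big).$$
Apply these bounds to the first cluster with $S=\mathcal C'\cap\mathbb H_{r_k}$, and then to the second with $S=\mathcal C\cap\mathbb H_{r_k}$. If $p_k\ge C_1\epsilon_k$, for a large enough constant $C_1$, the result is
$$\mathbf E\otimes\mathbf E[XY_k]\ge c\,p_kW,\qquad \mathbf E\otimes\mathbf E[X^2Y_k]\le Cp_kWB_{2r_{k+2}}\le Cp_kW^2,$$
where the last step uses (5.6). Since $A\subset\mathbb H_{r_{k+2}}$, Cauchy–Schwarz gives
$$p_k-p_{k+2}\ge\mathbf P\otimes\mathbf P[Y_k=1,\ X>0]\ge c\,p_k .$$
In all cases, then, $p_{k+2}\le\max\{(1-c)p_k,\ C_1\epsilon_k\}$. It follows that $p_k\le Ce^{-ck}$ for $k\le n$. With (5.5) this proves $q_L\le CB_L^{-c}$.

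*Point sources.* Let $|x|\ge L/2\ge2r$. After replacing $\Gamma$ by one of its images, we may choose coordinates in which $x_1=|x|$ and all $x_j\ge0$. We claim that
$$G(x-v)\ge G(x)\qquad\text{for }v\in\Gamma\cap\Lambda_r .$$
Set $y=x-v$. Any negative coordinate of $y$ satisfies $|y_j|\le v_j\le r\le y_1$. By (2.2), replacing $y_j$ by $0$ and adding $|y_j|$ to $y_1$ does not increase $G$. After these moves, every coordinate $y_i$ lies in $[0,x_i]$, and (2.2) proves the claim.

Take $k=n-2$ and apply the upper bound in Lemma 5.2 with $g=\delta_x$, $\delta=0$ and $A=A_{k+1}\cap\Gamma$. Together with (5.6) and (5.7), it gives
$$\pi_x(S)\le\pi(S)+C\epsilon_k\qquad\text{for all }S\subset\Lambda_{r_k}.$$
The same holds for $z$. Applying this to each cluster in turn,
$$\mathbf E_x\otimes\mathbf E_z[Y_k]\le p_k+C\epsilon_k\le CB_L^{-c}.$$
Since $\mathbb H_{r_k}\subset\mathbb H_r$, this is the second assertion. ∎

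## A Appendix

### A.1 Random currents: proof of Proposition 3.1

**Finite graphs.** Consider an Ising model on a finite set $V$ with couplings $J_{ab}\ge0$ and two-point function $G_V$. A current $\mathbf n$ assigns a nonnegative integer to each pair $\{a,b\}$. Its weight is $w(\mathbf n)=\prod J_{ab}^{\mathbf n(a,b)}/\mathbf n(a,b)!$, and $\partial\mathbf n$ is its set of vertices of odd degree. Put
$$\mathbb M^{A,B}[E]=\mathcal Z^{-2}\sum_{\partial\mathbf n_1=A,\ \partial\mathbf n_2=B}w(\mathbf n_1)w(\mathbf n_2)\mathbf 1_E,\qquad\mathcal Z=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n).$$
This measure has mass $\langle\sigma_A\rangle\langle\sigma_B\rangle$. Write $ab$ for $\{a\}\Delta\{b\}$. Connections, denoted $\leftrightarrow$, use the pairs on which $\mathbf n_1+\mathbf n_2>0$, and $\mathbf C(S)$ is the set of vertices connected to $S$, including $S$ itself.

We use the switching lemma [GHS70, A82], valid for events $E$ determined by $\mathbf n_1+\mathbf n_2$, and Aizenman's identity [A82]:
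$$\mathbb M^{A,B}[E,\,a\leftrightarrow b]=\mathbb M^{A\Delta ab,\,B\Delta ab}[E,\,a\leftrightarrow b],\qquad U_4(a,b,c,d)=-2\,\mathbb M^{ab,cd}[a\leftrightarrow c].$$
Let $\mu_{ab}$ be the distribution of $\mathcal C=\mathbf C(a)$ under $\mathbb M^{ab,\emptyset}$.

Fix $S\subset V$ and let $H=V\setminus\mathbf C(S)$. Let $G_H$ be the two-point function of the model restricted to $H$, set to zero if an argument lies outside $H$. Griffiths' inequality gives $0\le G_H\le G_V$. Once $H$ is fixed, the currents vanish between $H$ and its complement, and inside $H$ they are constrained only by their sources. Summing over the currents inside $H$, and writing $\mathbb E$ for expectation under $\mathbb M^{\emptyset,\emptyset}$, we find
$$\mathbb M^{ab,cd}[a,b,c,d\in H]=\mathbb E[G_H(a,b)G_H(c,d)],\qquad m(a,b):=\mu_{ab}[{\rm Av}_S]=\mathbb E[G_H(a,b)]. \tag{A.1}$$

*One point.* By switching and (A.1),
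$$\mu_{ab}[c\in\mathcal C;{\rm Av}_S]=\mathbb E[G_H(a,c)G_H(c,b)]. \tag{A.2}$$
In particular $\mu_{ab}[c\in\mathcal C]=G_V(a,c)G_V(c,b)$. Since $G_H\le G_V$, we also have
$$0\le m(a,c)G_V(c,b)-\mu_{ab}[c\in\mathcal C;{\rm Av}_S]\le G_V(a,c)\,\mu_{cb}[{\rm Av}_S^c]. \tag{A.3}$$

*Two points.* Take $S=\{d\}$ in (A.2). Then
$$\begin{aligned}\mu_{ab}[c,d\in\mathcal C]&=\mathbb E\big[G_V(a,c)G_V(c,b)-G_H(a,c)G_H(c,b)\big]\\&\le\mu_{ac}[d\in\mathcal C]\,G_V(c,b)+G_V(a,c)\,\mu_{cb}[d\in\mathcal C]\\&=G_V(c,d)\big(G_V(a,d)G_V(c,b)+G_V(a,c)G_V(d,b)\big).\end{aligned}$$
For general $S$, the decomposition behind (A.1) shows that $\mu_{ab}[c,d\in\mathcal C;{\rm Av}_S]$ is the $\mathbb E$-average of $\mu_{ab}[c,d\in\mathcal C]$ computed in the graph $H$. Apply the last bound in $H$, and replace $G_H$ by $G_V$ in the factors not containing $a$:
$$\mu_{ab}[c,d\in\mathcal C;{\rm Av}_S]\le G_V(c,d)\big(m(a,c)G_V(d,b)+m(a,d)G_V(c,b)\big). \tag{A.4}$$

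*Hitting a set.* Let $\mathcal B\subset V$ with $b\notin\mathcal B$. We claim that
$$\mu_{ab}[\mathcal C\cap\mathcal B\ne\emptyset;{\rm Av}_S]\le2\sum_{c\in\mathcal B,\ d\notin\mathcal B}J_{cd}\,m(a,c)\,G_V(d,b). \tag{A.5}$$
On the event in question, some open path from $b$ first enters $\mathcal B$ through an edge $dc$. Remove one unit of $\mathbf n_1$ or of $\mathbf n_2$ from that edge. The old weight is at most $J_{cd}$ times the new one, and the new configuration lies in
$$E=\{b\leftrightarrow d\}\cap\{a,b,c,d\in H\}.$$
The left side of (A.5) is therefore at most
$$\sum_{c\in\mathcal B,\ d\notin\mathcal B}J_{cd}\big(\mathbb M^{ab\Delta cd,\emptyset}[E]+\mathbb M^{ab,cd}[E]\big).$$
Switching the pair $cd$ bounds the second term by the first. Switching the pair $bd$ turns the first into $\mathbb M^{ac,bd}[E]$, which is at most $m(a,c)G_V(d,b)$ by (A.1). This proves (A.5).

*The Ursell function.* Decompose according to $\mathbf C(a)$. Then use (A.1) with $S=\mathcal C$, noting that $G_H\le G_{V\setminus S}$:
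$$\mathbb M^{ab,cd}[a\not\leftrightarrow c]=\int G_{V\setminus\mathcal C}(c,d)\,\mu_{ab}(d\mathcal C)\ge\mu_{ab}\otimes\mu_{cd}[\mathcal C\cap\mathcal C'=\emptyset].$$
The measures $\mathbb M^{ab,cd}$ and $\mu_{ab}\otimes\mu_{cd}$ have the same mass, so
$$|U_4(a,b,c,d)|\le2\,\mu_{ab}\otimes\mu_{cd}[\mathcal C\cap\mathcal C'\neq\emptyset]. \tag{A.6}$$

**Blocks.** By Simon and Griffiths [SG73], the $\phi^4$ model in $\Lambda_R$ is a limit, with convergence of all correlations, of Ising models of the following form as $N\to\infty$. Each site $x$ is replaced by a block $\mathcal B_x$ of $N$ spins, and $\phi_x=\alpha\sum_{a\in\mathcal B_x}\sigma_a$, where $\alpha=\alpha_N>0$. All pairs within a block have the same nonnegative coupling. Spins in neighboring blocks have coupling $J\alpha^2$. The Ising model itself is the case $N=\alpha=1$.

To a cluster $\mathbf C$ of spins, associate
$$\mathcal C=\{v:\mathbf C\cap\mathcal B_v\ne\emptyset\},\qquad\ell_v=\alpha^2N\,|\mathbf C\cap\mathcal B_v| .$$
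Let $M_{xy}$ be the image of $\alpha^2\sum_{a\in\mathcal B_x,\,b\in\mathcal B_y}\mu_{ab}$ under this map. Its mass is $\langle\phi_x\phi_y\rangle$.

Given a set $S$ of sites, apply the finite-graph results to the union of its blocks. The model is invariant under permutations of each block. So, for every $c\in\mathcal B_v$,
$$\alpha\sum_{a\in\mathcal B_x}m(a,c)=\frac{m_S(x,v)}{\alpha N},\qquad\alpha\sum_{a\in\mathcal B_x}G_V(a,c)=\frac{\langle\phi_x\phi_v\rangle}{\alpha N}.$$
Summing (A.3), (A.4) and (A.6) over blocks now gives (a), (b) and (d), with $G$ replaced by the two-point function of the approximating model. Summing (A.5) with $\mathcal B=\mathcal B_u$ gives (c) for $y\ne u$.

**Limits.** Let $N\to\infty$ and then $R\to\infty$, along subsequences on which all the $M_{xy}$ converge weakly in the product topology. The moment bounds give tightness, and uniform integrability of each $\ell_v$. The condition that $\ell$ vanish outside $\mathcal C$ is closed, and the indicators of ${\rm Av}_S$ and $\{u\in\mathcal C\}$ are continuous. Hence (a) and (c) pass to the limit, and so does (b), by Fatou's lemma. For $y=u$, property (c) is trivial because $\bar G(0)\ge1$.

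For (d), the first limit involves only finitely many sites. In the second, (c) and (2.1) bound the weight of $\{u\in\mathcal T\}$ by $C|u|^{-8}$ for large $|u|$, uniformly in $R$. So (d) passes to the limit as well. ∎

### A.2 The spectral representation: proof of (2.3)

The argument along the axes is classical [So82]. The use of the diagonal direction is from [AD21, Section 5.3].

Let $e$ be $e_i$ or $e_i-e_j$, and let $\theta$ be the reflection in the plane $e^\perp$. The box $\Lambda_R$ is invariant under $\theta$, and no edge joins the two open half-spaces. Given the field on the plane, the two halves are independent and identically distributed. Thus $\langle\Phi\,\overline{\theta\Phi}\rangle\ge0$ for every local function $\Phi$ of the field in $\{x\cdot e\ge0\}$.

For $q\perp e$, define
$$k(n)=\sum_{x\cdot e=n}G(x)e^{iq\cdot x}.$$
This sequence is real, even and summable. Given a finitely supported real sequence $(c_n)_{n\ge0}$, take
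$$\Phi=\sum_{x\in\Lambda_R,\ x\cdot e\ge0}c_{x\cdot e}\,e^{iq\cdot x}\phi_x .$$
Dividing $\langle\Phi\,\overline{\theta\Phi}\rangle$ by $R^3$ and letting $R\to\infty$ gives $\sum_{n,m\ge0}c_nc_mk(n+m)\ge0$. By Hamburger's theorem, $k(n)=\int s^{|n|}\nu_q(ds)$ for a positive measure $\nu_q$. This measure is carried by $(-1,1)$, because $k(n)\to0$. Hence, for $0<u<\pi$,
$$\widehat G(q\pm ue)=\int P_s(u)\,\nu_q(ds),\qquad P_s(u)=\frac{1-s^2}{1-2s\cos u+s^2}.$$

For every $s$, the function $(1-\cos u)P_s(u)$ increases on $[0,\pi]$. Also, $P_s$ decreases on $[0,\pi]$ if $s\ge0$ and increases if $s<0$. Thus $P_s(u')\le P_s(u)+P_s(\pi/2)$ for $0\le u\le u'\le\pi/2$. When $|q|\le1$, (2.1) gives $\widehat G(q+\frac\pi2e)\le C$. Using the continuity of $\widehat G$ to include $u=0$, we conclude that
$$(1-\cos u)\,\widehat G(ue_1)\ \text{ increases on }[0,\pi], \tag{A.7}$$
$$\widehat G(q+u'e)\le\widehat G(q+ue)+C\qquad\text{for }|q|\le1,\ |u|\le u'\le1. \tag{A.8}$$

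If $|p'|>1/4$, then (2.3) follows from (2.1). So let $|p|\le|p'|\le1/4$. By symmetry we may assume that all coordinates are nonnegative.

Using (A.8) along the axes to erase the three smaller coordinates of $p$ gives $\widehat G(p)\le\widehat G(|p|e_1)+C$. Using (A.8) with $e=e_1-e_j$ replaces the pair $(p'_1,p'_j)$ by $(p'_1+p'_j,0)$. Doing this for $j=2,3,4$ gives $\widehat G(\|p'\|_1e_1)\le\widehat G(p')+C$.

Finally, $|p|\le\|p'\|_1\le4|p'|\le1$, so (A.7) yields
$$|p|^2\,\widehat G(|p|e_1)\le C|p'|^2\,\widehat G(\|p'\|_1e_1).$$
These three inequalities give (2.3). ∎
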